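\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{introthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cone}{cone}

\title{Coboundary expansion and waists up to the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that cocompact lattices in simple groups of rank $r\geq 2$ satisfy a coboundary expansion inequality for small cochains in every degree below $r$, uniformly over finite covers and abelian coefficient groups. It follows that the finite volume quotients of an irreducible symmetric space of rank $r\geq2$ satisfy a uniform waist inequality in every codimension up to $r$. The proof also shows that finite quotients of Bruhat--Tits buildings are topological expanders in their top dimension, and it applies to some lattices without property (T).
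\end{abstract}

A family of Riemannian manifolds satisfies a uniform waist inequality in codimension $m$ if every map from a member $M$ to $\R^m$ has a fiber whose volume is at least a fixed multiple of $\vol(M)$. For $m=1$ this is the Riemannian form of an expander family. We prove that locally symmetric spaces have this property for every $m$ up to the rank.

\begin{introthm}\label{introthm:waist}
Let $X$ be an irreducible symmetric space of noncompact type, of dimension $N$ and rank $r\geq2$. There is a constant $c>0$ with the following property. If $M$ is a finite volume Riemannian manifold with universal cover $X$, and $f:M\to\R^m$ is continuous with $1\leq m\leq r$, then some fiber of $f$ has $(N-m)$-dimensional Hausdorff measure at least $c\vol(M)$.
\end{introthm}

The search for such families goes back to Gromov's work on topological expanders \cite{Gromov}. Bader and Sauer proved a uniform waist inequality in codimension two, for real analytic maps, for the finite covers of a closed manifold whose fundamental group has property (T) \cite{BaderSauer}. Fr\k{a}czyk and Lowe treated octonionic hyperbolic manifolds in codimension two using minimal submanifolds \cite{FL}. The strongest earlier result in higher codimension that we know of is in later work of Fr\k{a}czyk and Lowe, which we quote from memory. It treats compact quotients of split groups in codimensions up to a fixed fraction of the rank, about $n/8$ for $\mathrm{SL}_n\R$.

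Bader and Sauer deduce their inequality from the fact that, under property (T), integral coboundaries of degree two in finite covers have linearly bounded primitives. Rudd combined that fact with Poincar\'e duality to exclude property (T) for residually finite $\mathsf{PD}_3$ groups, and asked whether such expansion follows from a strengthening of property $(\tau)$ that falls short of (T) \cite{Rudd}. Theorem \ref{introthm:waist} rests on an expansion theorem that holds in all degrees below the rank, under a hypothesis of this kind.

We work in either of two settings.
\begin{itemize}
\item $X$ is a symmetric space of noncompact type, possibly reducible, and $G$ is the identity component of its isometry group.
\item $X$ is the Bruhat--Tits building of a simply connected, almost simple, isotropic group over a nonarchimedean local field of characteristic other than $2$, and $G$ is the group of rational points modulo its center.
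\end{itemize}
Let $r$ be the rank of $X$. Let $\Gamma<G$ be a cocompact lattice acting freely on $X$, and fix a $\Gamma$-invariant triangulation of $X$, smooth in the first setting. We say that a family of finite index subgroups $\Lambda<\Gamma$ has \emph{strong property $(\tau)$} if, for some fixed $k$, each $L^2_0(\Lambda\backslash G)^{\otimes k}$ is weakly contained in $L^2(G)$. When $G$ is simple and $r\geq2$, the family of all finite index subgroups has this property; see Theorem \ref{thm:cowling}. For a cochain $\psi$ on a finite complex, let $\#\psi$ be its Hamming norm, the number of cells on which it is nonzero.

\begin{introthm}\label{introthm:expansion}
Given a family with strong property $(\tau)$, there are constants $\e,C>0$ such that the following holds. Let $\Lambda$ be in the family, let $A$ be an abelian group, and let $0\leq j<r$. For every $\psi\in C^j(\Lambda\backslash X;A)$ with $\#\psi\leq\e[\Gamma:\Lambda]$, there is $b\in C^{j-1}(\Lambda\backslash X;A)$ with
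\[\#b\leq C\,\#\psi\quad\text{and}\quad\#(\psi-db)\leq C\,\#d\psi.\]
\end{introthm}

Here and below $C^{-1}=0$. Theorem \ref{introthm:expansion} implies cosystolic expansion.

\begin{cor}\label{cor:cosystolic}
In the setting of Theorem \ref{introthm:expansion}, let $1\leq j<r$. Every $j$-cocycle that is not a coboundary is nonzero on more than $\e[\Gamma:\Lambda]$ cells. After increasing $C$, every $j$-coboundary $z$ has a primitive $b$ with $\#b\leq C\,\#z$.
\end{cor}

For symmetric spaces, Poincar\'e duality turns this into linear systolic and isoperimetric inequalities in all codimensions below the rank; see Proposition \ref{prop:duality}. For $A=\Z$ the Hamming norm differs from the $\ell^1$-norm of \cite{BaderSauer,Rudd}, and we make no claim about the latter.

The congruence subgroups of a cocompact quaternionic lattice in $(\mathrm{PSL}_2\R)^r$ have strong property $(\tau)$, by the Jacquet--Langlands correspondence and \cite{GJ}. These lattices do not have property (T). For $r\geq3$, Corollary \ref{cor:cosystolic} therefore gives a positive answer to the Hamming version of Rudd's question in the setting of lattices.

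The combinatorial counterpart of Theorem \ref{introthm:waist} is the following.

\begin{introthm}\label{introthm:overlap}
Given a family with strong property $(\tau)$, there is $c>0$ such that the following holds. For $\Lambda$ in the family and $1\leq m\leq r$, every continuous map from the $m$-skeleton of $\Lambda\backslash X$ to $\R^m$ has a point lying in the images of at least a fraction $c$ of the $m$-simplices.
\end{introthm}

Kaufman, Kazhdan and Lubotzky, and then Evra and Kaufman, proved cosystolic expansion and topological overlap for proper skeleta of quotients of buildings with large residue field \cite{KKL,EK}. Their arguments use the expansion of links. Theorem \ref{introthm:overlap} applies to the whole complex and needs no lower bound on the size of the residue field. Since overlap passes from a finite cover to its base, it includes the Ramanujan complexes of \cite{LSV} of dimension at least two in odd characteristic.

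The proof of Theorem \ref{introthm:expansion} is an induction over parabolic subgroups. Its outline comes from vanishing theorems with Banach coefficients. Bader and Sauer used ultrapowers to turn vanishing in one degree into a bound on primitives in the next, and combined this with an induction over Levi subgroups \cite{BaderSauerHigher}. Monod used a measurable resolution built from the Tits building in bounded cohomology \cite{Monod}. With Banach coefficients one can average over a central subgroup, which is impossible with coefficients such as $\F_2$. The main new step is Proposition \ref{prop:tame}, which replaces averaging. We move a cocycle off its own support by a mixing flow, fill the difference of the two cocycles efficiently, and cut the filling between them.

\section{Coboundary expansion and ultraproducts}

In this section we set notation and reduce expansion to a vanishing statement.

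\subsection{Group cohomology and supports}

Fix a point $o\in X$, a special vertex if $X$ is a building, and let $K$ be its stabilizer. Choose a maximal split torus whose flat contains $o$, and a set $\Delta$ of simple roots, so that $|\Delta|=r$. For $I\subseteq\Delta$, let $P_I$ be the standard parabolic subgroup whose Levi subgroup $L_I$ has simple roots $I$. Thus $P_\emptyset$ is minimal and $P_\Delta=G$.

The group $K$ acts transitively on $F_I=G/P_I$, and we give $F_I$ its $K$-invariant probability measure. Each element of $G$ changes this measure by a bounded factor. For $J\subseteq I$, the projection $F_J\to F_I$ preserves measure.

Let $(\Omega,\mu)$ be a standard probability space with a measure preserving $\Gamma$-action. The induced space
\[Y=\Gamma\backslash(\Omega\times G)\]
has a probability measure invariant under the right action of $G$. We call $\Omega$ \emph{$k$-tempered} if $L^2_0(Y)^{\otimes k}$ is weakly contained in $L^2(G)$. When $\Omega=\Gamma/\Lambda$ we have $Y=\Lambda\backslash G$.

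\begin{thm}[Cowling \cite{Cowling}; see also \cite{Oh}]\label{thm:cowling}
Suppose that $G$ is simple and $r\geq2$. There is $k$ such that $\pi^{\otimes k}$ is weakly contained in $L^2(G)$ for every unitary representation $\pi$ of $G$ without nonzero invariant vectors. In particular, every ergodic $\Omega$ is $k$-tempered.
\end{thm}

From now on $k$ is fixed, every $\Omega$ is $k$-tempered, and $A$ is a countable abelian group. Constants may depend on $X$, $\Gamma$, $k$ and the choices made in this section, but never on $\Omega$ or $A$.

Write $|E|$ for the measure of a set $E\subseteq\Omega\times F_I$. For $J\subseteq I$, we identify $E$ with its preimage in $\Omega\times F_J$. Let $V_I$ be the group of measurable functions $\Omega\times F_I\to A$ modulo null sets, and let $|v|$ be the measure of the support of $v\in V_I$. This norm is complete, by the Borel--Cantelli lemma. The diagonal action makes $V_I$ a $\Gamma$-module, and each element of $\Gamma$ changes norms by a bounded factor.

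Choose a set $\Sigma_j$ of oriented representatives for the finitely many $\Gamma$-orbits of $j$-simplices of $X$. For a $\Gamma$-module $V$, set
\[C^j(V)=\hom_{\Z\Gamma}(C_j(X),V)\cong V^{\Sigma_j}.\]
This complex computes $H^*(\Gamma;V)$. The norm of a cochain is the sum of the norms of its values on $\Sigma_j$. We often view $c\in C^j(V_I)$ as a function satisfying
\[c(\gamma\sigma,\gamma\omega,\gamma\xi)=c(\sigma,\omega,\xi).\]
We write $c|_E$ for the cochain whose value on each $\sigma\in\Sigma_j$ agrees with $c(\sigma)$ on $E$ and is zero elsewhere. This operation need not commute with $d$.

We say that $V_I$ \emph{expands in degree $j$} if there are constants $\e,C>0$ such that, for all $\Omega$ and $A$ and every $\psi\in C^j(V_I)$ with $|\psi|\leq\e$, there is $b\in C^{j-1}(V_I)$ with
\[|b|\leq C|\psi|\quad\text{and}\quad|\psi-db|\leq C|d\psi|.\]

\subsection{Vanishing to expansion}

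Fix a nonprincipal ultrafilter on the positive integers. All limits in $n$ are taken along it. A \emph{scale} is a sequence $(\Omega_n,A_n,w_n)$, where the $w_n$ are positive real numbers with $\lim w_n=0$. Given a scale and a sequence $v=(v_n)$ of elements of the corresponding groups $V_I$, set
\[\norm{v}=\lim|v_n|/w_n.\]
Let $\cV_I$ be the group of sequences of finite norm modulo those of norm zero. It is a $\Gamma$-module, and like every metric ultraproduct it is complete. For a sequence of sets $E=(E_n)$ we define $\norm{E}$ in the same way, and we take $v|_E$ termwise.

\begin{lem}\label{lem:vanishing}
If $H^j(\Gamma;\cV_I)=0$ for every scale, then $V_I$ expands in degree $j$.
\end{lem}

\begin{proof}
We claim that there is an integer $n$ with the following property. Whenever $0<|\psi|\leq1/n$ and $|d\psi|\leq|\psi|/n$, there is $b$ with $|b|\leq n|\psi|$ and $|\psi-db|\leq|\psi|/2$.

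If not, choose a counterexample $\psi_n$ for each $n$ and set $w_n=|\psi_n|$. This defines a scale, and $(\psi_n)$ is a cocycle in $C^j(\cV_I)$. Let $(b_n)$ be a primitive. For almost every $n$ with respect to the ultrafilter, $|b_n|\leq nw_n$ and $|\psi_n-db_n|\leq w_n/2$. This contradiction proves the claim.

Now take $\psi$ with $|\psi|\leq1/n$, and repeatedly replace $\psi$ by $\psi-db$ for as long as the claim applies. Each step at least halves the norm and leaves $d\psi$ unchanged. The cochains $b$ have a convergent sum, whose norm is at most $2n$ times that of the original $\psi$. If the process stops, the remainder has norm at most $n|d\psi|$. If it does not, the remainder tends to zero. So we can take $\e=1/n$ and $C=2n$.
\end{proof}

\begin{lem}\label{lem:primitive}
If $V_J$ expands in degree $j-1$ with constant $C$, then for every scale, every coboundary $z\in C^j(\cV_J)$ has a primitive of norm at most $C\norm{z}$.
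\end{lem}

\begin{proof}
Write $z=d\psi$ with $\psi=(\psi_n)$. Since $\norm\psi$ is finite and $\lim w_n=0$, we have $|\psi_n|\leq\e$ for almost every $n$. For these $n$, subtract a coboundary from $\psi_n$ to bring its norm down to at most $C|d\psi_n|$.
\end{proof}

Let $J\subseteq I$. An \emph{$I$-set} is a sequence $E$ of measurable sets $E_n\subseteq\Omega_n\times F_I$ with $\norm E<\infty$. Finite unions and $\Gamma$-translates of $I$-sets are $I$-sets. We call $v\in\cV_J$ \emph{$I$-tame} if
\[\inf\{\norm{v-v|_E}~:~E\text{ is an $I$-set}\}=0.\]
The $I$-tame elements form a closed submodule $\cV_J^I\subseteq\cV_J$, and $\cV_I^I=\cV_I$.

\section{Flags and expansion}

We prove that $V_I$ expands in all degrees below $|I|$. To do so, we resolve $\cV_I$ by the modules $\cV_J^I$ with $J\subsetneq I$, and show that tameness gives one more degree of vanishing than the inductive hypothesis gives for $\cV_J$.

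\subsection{Resolution by flags}

A point $\eta\in F_I$ is a simplex of the spherical building at infinity of $X$; it is the empty simplex if $I=\Delta$. Its link $B_\eta$ is a spherical building of dimension $|I|-1$. The $p$-simplices of $B_\eta$ are the points over $\eta$ in the spaces $F_J$ with $J\subseteq I$ and $|I\setminus J|=p+1$. We orient simplices by ordering $\Delta$, and we use augmented chain complexes.

The following cone construction is standard; compare \cite{Gromov,LMM}.

\begin{lem}\label{lem:cone}
Let $|I|\geq2$. For each chamber $\theta$ of $B_\eta$ and each simplex $\tau$ of $B_\eta$ with $-1\leq\dim\tau\leq|I|-2$, there is an integral chain $\cone_\theta\tau$ in $B_\eta$ such that
\[\partial\cone_\theta\tau+\cone_\theta\partial\tau=\tau.\]
The construction is $G$-equivariant and Borel in $(\eta,\theta,\tau)$, and the chains involve a bounded number of simplices.
\end{lem}

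\begin{proof}
First work in the Coxeter complex of $B_\eta$, with a fixed chamber $\theta_0$. Define the hull of $\tau$ to be the intersection of all half-apartments containing $\theta_0$ and $\tau$. There is at least one such half-apartment, since $\tau$ lies in a wall. The hull is therefore a proper convex subset of the sphere with nonempty interior, so it is contractible. It contains the hulls of the faces of $\tau$. By induction on dimension, we can choose $\cone_{\theta_0}\tau$ inside the hull so that the formula holds.

In $B_\eta$, choose an apartment containing $\theta$ and $\tau$, and transport this chain by the type-preserving isomorphism taking $\theta_0$ to $\theta$. Two such apartments meet in a convex chamber subcomplex. This contains the hull, and the two identifications agree on it \cite{AB}. So the result is independent of the apartment, satisfies the formula, and is equivariant. It is Borel because $G$ has finitely many orbits of triples $(\eta,\theta,\tau)$.
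\end{proof}

Set
\[\cD^p=\bigoplus_{J\subseteq I,\ |I\setminus J|=p+1}\cV_J^I,\qquad -1\leq p\leq|I|-1.\]
Pullback preserves norms and tameness, so the alternating sum of pullbacks is a map of $\Gamma$-modules $\delta:\cD^p\to\cD^{p+1}$. Over each point $(\omega,\eta)$, it is the simplicial coboundary of $B_\eta$.

\begin{prop}\label{prop:resolution}
For $I\neq\emptyset$ and every scale, the sequence
\[0\to\cV_I\to\cD^0\to\cD^1\to\cdots\to\cD^{|I|-1}\]
is exact.
\end{prop}

\begin{proof}
The first map is injective because pullback preserves norms. Let $0\leq p\leq|I|-2$.

We begin with a single pair $(\Omega,A)$ and a Borel representative $z$ of an element of $\bigoplus_{|I\setminus J|=p+1}V_J$. Over $y=(\omega,\eta)\in\Omega\times F_I$, it is a $p$-cochain on $B_\eta$. The stabilizer $K_\eta$ of $\eta$ in $K$ is transitive on the simplices of each type in $B_\eta$. Let $|z|_y$ be the sum over types of the $K_\eta$-invariant probability of the support. Then $|z|=\int|z|_y\,dy$.

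For a chamber $\theta$ of $B_\eta$, set $(h_\theta z)(\tau)=z(\cone_\theta\tau)$. By Lemma \ref{lem:cone},
\[z-\delta h_\theta z=h_\theta\delta z.\]
Choose $\theta$ and a simplex $\tau$ of a given type independently at random. The expected counting measure on the support of $\cone_\theta\tau$ is $K_\eta$-invariant and has bounded mass. On each type, it is thus a bounded multiple of the invariant probability measure. Hence there is a constant $C$ such that
\[\int|h_\theta z|_y\,d\theta\leq C|z|_y\quad\text{and}\quad\int|h_\theta\delta z|_y\,d\theta\leq C|\delta z|_y.\]
By Markov's inequality, for a set of chambers of measure at least $1/3$, both integrands are at most three times these bounds. Choose such a chamber measurably in $y$, off a null set. We obtain a measurable $(p-1)$-cochain $b$ with
\[|b|_y\leq3C|z|_y\quad\text{and}\quad|z-\delta b|_y\leq3C|\delta z|_y\]
for almost every $y$.

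Now apply this termwise to $z\in\cD^p$ with $\delta z=0$. The second inequality gives $\delta b=z$. The first gives $\norm b\leq3C\norm z$, and also $\norm{b-b|_E}\leq3C\norm{z-z|_E}$ for every $I$-set $E$. So $b$ is $I$-tame.
\end{proof}

\subsection{Flowing toward a flag}

Fix $J\subsetneq\Delta$. Choose an element $a$ of the split torus with $|\alpha(a)|=1$ for $\alpha\in J$ and $|\alpha(a)|>1$ for $\alpha\in\Delta\setminus J$. The points $a^to$, for integers $t\geq0$, lie on a geodesic ray. The stabilizer of its endpoint is $P_J$, so we can identify $F_J$ with the $G$-orbit of this endpoint.

For $\xi\in F_J$, let $\varphi_t^\xi:X\to X$ move every point a distance $t\dist(o,ao)$ along the ray toward $\xi$. Since $X$ is CAT(0), the distance between asymptotic rays is nonincreasing. Thus $\varphi_t^\xi$ is $1$-Lipschitz. For $g\in G$ we have
\[\varphi_t^{g\xi}(gx)=g\varphi_t^\xi(x)\quad\text{and}\quad\varphi_t^{gP_J}(go)=ga^to.\]

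\begin{lem}\label{lem:decay}
Let $J\subsetneq I$. There are numbers $\kappa_t\to0$, independent of $\Omega$, such that all $(K\cap L_I)$-invariant measurable sets $U,U'\subseteq Y$ satisfy
\[|Ua^t\cap U'|\leq|U||U'|+\kappa_t\sqrt{|U||U'|}.\]
\end{lem}

\begin{proof}
Let $\pi$ be the representation on $L^2_0(Y)$. The restriction of $\pi^{\otimes k}$ to $L_I$ is weakly contained in $L^2(L_I)$. By \cite[Theorem 2]{CHH}, its matrix coefficients at $(K\cap L_I)$-invariant unit vectors are bounded by the Harish-Chandra function $\Xi$ of $L_I$. Applying this to tensor powers of invariant unit vectors $u,u'$ gives $|\langle\pi(a^t)u,u'\rangle|\leq\Xi(a^t)^{1/k}$.

For $\alpha\in I\setminus J$ we have $|\alpha(a^t)|\to\infty$. So $a^t$ tends to infinity modulo the center of $L_I$, and $\Xi(a^t)\to0$. The lemma follows by applying the bound to the mean zero parts of the indicator functions of $U$ and $U'$.
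\end{proof}

\begin{prop}\label{prop:flow}
There are cochain maps $T_t$ on $C^*(V_J)$, and homomorphisms $H_t$ of degree $-1$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $1-T_t=dH_t+H_td$, and $H_t$ is bounded by a constant depending on $t$.
\item We have $|T_tc|\leq C_0|c|$, with $C_0$ independent of $t$.
\item Let $J\subsetneq I$ and $E,E'\subseteq\Omega\times F_I$. If $c=c|_{E'}$, then
\[\big|(T_tc)|_E\big|\leq C_0\Big(|E||E'|+\kappa_t\sqrt{|E||E'|}\Big).\]
\end{enumerate}
\end{prop}

\begin{proof}
We first approximate $\varphi_t^\xi$ by an augmentation preserving chain map $\Phi_t^\xi$ on $C_*(X)$. We require it to be Borel in $\xi$ and to satisfy $\Phi_t^{\gamma\xi}(\gamma\sigma)=\gamma\Phi_t^\xi(\sigma)$. We also require $\Phi_t^\xi(\sigma)$ to lie within a distance of $\varphi_t^\xi(\sigma)$ that is bounded independently of $t$, $\xi$ and $\sigma$.

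Send each vertex in $\Sigma_0$ to a vertex nearest its image. Suppose that $\Phi_t$ is defined below degree $j$, and let $\sigma\in\Sigma_j$. Since $\varphi_t^\xi$ is $1$-Lipschitz, the reduced cycle $\Phi_t^\xi(\partial\sigma)$ lies in a ball of bounded radius centered on $\varphi_t^\xi(\sigma)$. Balls in $X$ are contractible, so this cycle bounds a simplicial chain in a ball whose radius is larger by a fixed amount. Let $\Phi_t^\xi(\sigma)$ be such a chain, and extend equivariantly. Taking the first valid choice in a fixed enumeration at each step makes the construction Borel.

The same induction gives an equivariant Borel chain homotopy $\Psi_t^\xi$ with $1-\Phi_t^\xi=\partial\Psi_t^\xi+\Psi_t^\xi\partial$. Here $\Psi_t^\xi(\sigma)$ lies within a distance of $\sigma$ that is bounded in terms of $t$. Set
\[(T_tc)(\sigma,\omega,\xi)=c(\Phi_t^\xi\sigma,\omega,\xi)\quad\text{and}\quad(H_tc)(\sigma,\omega,\xi)=c(\Psi_t^\xi\sigma,\omega,\xi).\]
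The support of $(H_tc)(\sigma)$ lies in the union of the supports of $c(\sigma')$ for finitely many simplices $\sigma'$, which depend only on $\sigma$ and $t$. This proves (i).

For the other two parts we pass to $Y$. For $\rho\geq1$, let $G_\rho=\{g:\dist(o,go)\leq\rho\}$. For $E\subseteq\Omega\times F_J$, let $E^\rho\subseteq Y$ be the image of
\[\{(\omega,g)~:~g\in G_\rho,\ (\omega,gP_J)\in E\}.\]
Since $G_\rho$ is left $K$-invariant, the displayed set has measure $|E|$ times the Haar measure of $G_\rho$. Its projection to $Y$ has fibers of cardinality at most that of $\Gamma\cap G_{2\rho}$. Thus $|E^\rho|$ and $|E|$ agree up to a factor bounded in terms of $\rho$.

Suppose that $c\in C^j(V_J)$ satisfies $c=c|_{E'}$, where $E'\subseteq\Omega\times F_J$. Let $D$ be the union of the supports of $(T_tc)(\sigma)$ over $\sigma\in\Sigma_j$. We claim that
\begin{equation}\label{eq:flow}
D^1a^t\subseteq(E')^\rho
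\end{equation}
for some $\rho$ independent of $t$. Take $g\in G_1$, set $\xi=gP_J$, and suppose that $(\omega,\xi)\in D$. For some $\sigma,\sigma'\in\Sigma_j$ and $\gamma\in\Gamma$, the simplex $\gamma\sigma'$ occurs in $\Phi_t^\xi\sigma$ and $c(\gamma\sigma',\omega,\xi)\neq0$. The second fact gives $(\gamma^{-1}\omega,\gamma^{-1}\xi)\in E'$. The first shows that $\gamma o$ is within a bounded distance $\rho$ of $\varphi_t^\xi(go)=ga^to$. As $a\in P_J$, we have $\gamma^{-1}ga^tP_J=\gamma^{-1}\xi$. So $(\gamma^{-1}\omega,\gamma^{-1}ga^t)$ represents a point of $(E')^\rho$, which proves \eqref{eq:flow}.

Since $a$ preserves the measure on $Y$, it follows that $|D|$ is at most a constant times $|E'|$. Taking $E'$ to be the union of the supports of the $c(\sigma)$, for $\sigma\in\Sigma_j$, gives (ii).

In (iii), the sets $E^1$ and $(E')^\rho$ are invariant under $K\cap L_I$, because right multiplication by this group changes neither $go$ nor $gP_I$. By \eqref{eq:flow},
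\[(D\cap E)^1a^t\subseteq E^1a^t\cap(E')^\rho.\]
Lemma \ref{lem:decay} now gives (iii), after increasing $C_0$.
\end{proof}

\subsection{Mixing to vanishing}

We now turn to the step that gains a degree.

\begin{prop}\label{prop:tame}
Let $J\subsetneq I$ and $j\geq0$. If $j\geq1$, suppose that $V_J$ expands in degree $j-1$. Then $H^j(\Gamma;\cV_J^I)=0$ for every scale.
\end{prop}

\begin{proof}
By Proposition \ref{prop:flow}, the operators $T_t$ and $H_t$ act termwise on $C^*(\cV_J)$. We first show that every $c\in C^j(\cV_J^I)$ and every $I$-set $E$ satisfy
\begin{equation}\label{eq:mixing}
\norm{(T_tc)|_E}\to0\quad\text{as }t\to\infty.
\end{equation}
By tameness and part (ii), we may assume that $c=c|_{E'}$ for an $I$-set $E'$. Divide the inequality in part (iii) by $w_n$. The term $|E_n||E'_n|/w_n$ has limit zero, because $\lim w_n=0$. We are left with the bound $C_0\kappa_t\sqrt{\norm E\norm{E'}}$, which proves \eqref{eq:mixing}.

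Let $c\in C^j(\cV_J^I)$ be a nonzero cocycle. If $j=0$, then $T_tc=c$ by part (i). So $c|_E=0$ for every $I$-set $E$, contradicting tameness.

Suppose that $j\geq1$. Then $c-T_tc=dH_tc$ is a coboundary in $C^j(\cV_J)$ of norm at most $(1+C_0)\norm c$. By Lemma \ref{lem:primitive}, there is $b_t\in C^{j-1}(\cV_J)$ with
\[db_t=c-T_tc\quad\text{and}\quad\norm{b_t}\leq C_1\norm c,\]
where $C_1$ is independent of $t$ and $c$.

We cut $b_t$ near the support of $c$. Choose an $I$-set $E_0$ with $\norm{c-c|_{E_0}}\leq\norm c/6$. Choose a finite symmetric set $S\subseteq\Gamma$, containing $1$, such that every codimension one face of a simplex in $\Sigma_j$ lies in $S\Sigma_{j-1}$. The $I$-sets $E_i=S^iE_0$ increase with $i$, and
\[E_{i-1}\subseteq s^{-1}E_i\subseteq E_{i+1}\quad\text{for }s\in S.\]
For any $b\in C^{j-1}(\cV_J)$ and $\sigma\in\Sigma_j$, the value $(db)(\sigma)$ is a sum of terms $\pm s\,b(\tau)$ with $s\in S$ and $\tau\in\Sigma_{j-1}$. The corresponding term of $d(b|_{E_i})-(db)|_{E_i}$ is $\pm s\big(b(\tau)|_{E_i}-b(\tau)|_{s^{-1}E_i}\big)$. Hence there is a constant $C_2$ such that
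\begin{equation}\label{eq:cut}
\norm{d(b|_{E_i})-(db)|_{E_i}}\leq C_2\norm{b|_{E_{i+1}\setminus E_{i-1}}}.
\end{equation}

Fix an integer $\ell\geq12C_1C_2$. By \eqref{eq:mixing}, we can then fix $t$ with $\norm{(T_tc)|_{E_\ell}}\leq\norm c/6$. Each point lies in at most two of the sets $E_{i+1}\setminus E_{i-1}$. So for $b=b_t$ and some $1\leq i\leq\ell$, the right side of \eqref{eq:cut} is at most $2C_2\norm{b_t}/\ell\leq\norm c/6$.

Set $b'=b_t|_{E_i}$. This cochain is $I$-tame, and $\norm{b'}\leq C_1\norm c$. Moreover,
\[c-db'=(c-c|_{E_i})+(T_tc)|_{E_i}+\big((db_t)|_{E_i}-d(b_t|_{E_i})\big).\]
Each of the three terms has norm at most $\norm c/6$. Thus $c-db'$ is an $I$-tame cocycle of norm at most $\norm c/2$.

Repeat the argument with $c-db'$ in place of $c$. The norms of the resulting cochains $b'$ are bounded by a geometric series. Since $\cV_J^I$ is complete, their sum converges to a primitive of $c$.
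\end{proof}

We can now prove the expansion theorem in its measurable form.

\begin{thm}\label{thm:main}
For every $I\subseteq\Delta$, the module $V_I$ expands in all degrees $0\leq j<|I|$.
\end{thm}

\begin{proof}
We induct on $|I|$; for $I=\emptyset$ there is nothing to prove. Fix a scale. By the inductive hypothesis and Proposition \ref{prop:tame}, we have $H^q(\Gamma;\cV_J^I)=0$ whenever $J\subsetneq I$ and $q\leq|J|$. That is,
\[H^q(\Gamma;\cD^p)=0\quad\text{for }p\geq0\text{ and }p+q<|I|.\]

Let $Z^p$ be the image of $\delta:\cD^{p-1}\to\cD^p$. By Proposition \ref{prop:resolution}, we have $Z^0\cong\cV_I$, and for $0\leq p\leq|I|-2$ there is a short exact sequence
\[0\to Z^p\to\cD^p\to Z^{p+1}\to0.\]
For $j<|I|$, the connecting maps give a chain of surjections
\[H^0(\Gamma;Z^j)\to H^1(\Gamma;Z^{j-1})\to\cdots\to H^j(\Gamma;Z^0).\]
The first group is contained in $H^0(\Gamma;\cD^j)=0$. So $H^j(\Gamma;\cV_I)=0$ for every scale, and Lemma \ref{lem:vanishing} finishes the proof.
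\end{proof}

\begin{proof}[Proof of Theorem \ref{introthm:expansion}]
We may replace $A$ by the subgroup generated by the values of $\psi$, so that it is countable. Take $I=\Delta$ and $\Omega=\Gamma/\Lambda$. Then $C^*(V_\Delta)=C^*(\Lambda\backslash X;A)$ and $|\psi|=\#\psi/[\Gamma:\Lambda]$. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cosystolic}]
By Theorem \ref{introthm:expansion}, a $j$-cocycle $z$ with $\#z\leq\e[\Gamma:\Lambda]$ has a primitive $b$ with $\#b\leq C\,\#z$. This proves the first claim, and the second for small $z$. If $z$ is a coboundary with $\#z>\e[\Gamma:\Lambda]$, then any primitive will do, since the number of cells of $\Lambda\backslash X$ is proportional to $[\Gamma:\Lambda]$.
\end{proof}

\subsection{Poincar\'e duality}

Suppose that $X$ is a symmetric space of dimension $N$. Give $\Lambda\backslash X$ the cell structure dual to its triangulation.

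\begin{prop}\label{prop:duality}
Let $\Lambda$ range over a family with strong property $(\tau)$, and let $z$ be a cellular $(N-j)$-cycle in $\Lambda\backslash X$ with any abelian coefficients, where $1\leq j<r$. If $z$ is homologically nontrivial, then $\#z>\e[\Gamma:\Lambda]$. Otherwise $z$ bounds a chain with at most $C\,\#z$ cells.
\end{prop}

\begin{proof}
Since $G$ is connected, $\Lambda\backslash X$ is orientable. Passing from simplices to dual cells identifies $j$-cochains with $(N-j)$-chains. It preserves Hamming norms and takes $d$ to $\pm\partial$. Apply Corollary \ref{cor:cosystolic}.
\end{proof}

\section{Overlap and waists}

\subsection{Expansion to overlap}

We use Gromov's filling argument \cite{Gromov}; see also \cite{DKW}. In its usual form, it needs efficient primitives for all coboundaries of degree $m$, which Corollary \ref{cor:cosystolic} supplies only for $m<r$. To reach $m=r$, we carry a small primitive along paths in the target.

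\begin{thm}\label{thm:overlap}
There is $\beta>0$ with the following property. Let $\Omega$ be $k$-tempered and let $1\leq m\leq r$. Let $f:\Omega\times X^{(m)}\to\R^m$ be $\Gamma$-invariant, measurable in the first variable, and continuous in the second. Then there is $y\in\R^m$ with
\[\sum_{\sigma\in\Sigma_m}\mu\{\omega~:~y\in f(\omega,\sigma)\}\geq\beta.\]
\end{thm}

\begin{proof}
Suppose that the sum is less than $\beta$ for every $y$. We obtain a contradiction when $\beta$ is small enough. Identify $\R^m$ with the open cube $(1,2)^m$ inside $Q=[0,3]^m$. The sets $f(\omega,\sigma)$ and $Q$ are compact, so there is $s>0$ such that
\begin{equation}\label{eq:near}
\sum_{\sigma\in\Sigma_m}\mu\{\omega~:~\dist(y,f(\omega,\sigma))\leq s\}<\beta\quad\text{for every }y\in Q.
\end{equation}

We first replace $f$ by a cochain map. Subdivide $Q$ by a fine cubical grid, and let $X'$ be an iterated barycentric subdivision of $X^{(m)}$. For a simplex $\tau$ of $X'$, let $R(\omega,\tau)$ be the smallest box with vertices on the grid that contains $f(\omega,\tau)$. Choose the grid, and then $X'$, fine enough that the following hold.
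\begin{itemize}
\item No box $R(\omega,\tau)$ meets the $m$-cell $q_0$ at the origin.
\item Outside a set of $\omega$ of measure less than $\beta$, the box $R(\omega,\tau)$ has diameter at most $s$ for every $\tau$ contained in a simplex of $\Sigma_0\cup\dots\cup\Sigma_m$.
\end{itemize}

The boxes are contractible, and $R(\omega,\tau)$ contains the boxes of the faces of $\tau$. By induction on dimension, there are chain maps
\[f_\omega:C_*(X';\F_2)\to C_*(Q;\F_2)\]
that send vertices to vertices and carry $\tau$ into $R(\omega,\tau)$. By making the first valid choice on each orbit representative, we arrange that they are measurable in $\omega$ and that $f_{\gamma\omega}(\gamma\tau)=f_\omega(\tau)$. We apply $f_\omega$ to simplices of $X^{(m)}$ by subdividing them.

Take $A=\F_2$. We identify a $j$-cell $q$ of $Q$ with its indicator cochain, and write $\delta$ for the coboundary of $Q$. Define $\Theta(q)\in C^j(V_\Delta)$ by letting $\Theta(q)(\sigma,\omega)$ be the coefficient of $q$ in $f_\omega(\sigma)$, and extend $\Theta$ linearly. Then $d\Theta=\Theta\delta$ in degrees below $m$, and $\Theta$ takes the constant $0$-cochain $1$ to the constant $0$-cochain $1$. Every simplex of $X^{(m)}$ is a face of a translate of a simplex in $\Sigma_m$. So \eqref{eq:near} and the choice of subdivisions give
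\[|\Theta(q)|\leq\beta'\quad\text{for every cell }q,\]
where $\beta'$ is $2\beta$ times the number of $\Gamma$-orbits of simplices of $X$.

Let $\e$ and $C$ be expansion constants for $V_\Delta$ in all degrees below $r$, given by Theorem \ref{thm:main}. By downward induction on $j$, we construct linear maps $h:C^j(Q;\F_2)\to C^{j-1}(V_\Delta)$ such that every $j$-cell $q$ satisfies
\begin{equation}\label{eq:homotopy}
dh(q)=\Theta(q)+h(\delta q)\quad\text{and}\quad|h(q)|\leq B_j\beta'.
\end{equation}
The constants $B_j$ depend only on $C$ and $m$.

For $j=m$ we have $\delta q=0$, and we take $B_m=C$. Set $h(q_0)=0$, which works because $\Theta(q_0)=0$. Suppose that $h(q)$ has been defined and that $q'$ is an $m$-cell meeting $q$ in an $(m-1)$-cell $e$. The cochain $\psi=h(q)+\Theta(e)$ satisfies
\[d\psi=\Theta(q')\quad\text{and}\quad|\psi|\leq(C+1)\beta'.\]
For small $\beta$ this norm is at most $\e$. Expansion in degree $m-1$ then gives a cochain $h(q')=\psi-db$ of norm at most $C|\Theta(q')|\leq C\beta'$. The bound does not deteriorate from one cell to the next. We can therefore define $h$ on all $m$-cells by following a spanning tree of their adjacency graph.

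Now let $q$ be a $j$-cell with $j<m$. By \eqref{eq:homotopy} in degree $j+1$, the cochain $z=\Theta(q)+h(\delta q)$ is a cocycle. The cell $q$ is a face of at most $2m$ cells of dimension $j+1$, so $|z|\leq(1+2mB_{j+1})\beta'$. For small $\beta$ this is at most $\e$. Expansion in degree $j$ gives $h(q)$ with $dh(q)=z$ and $|h(q)|\leq C|z|$. This completes the induction.

For $j=0$ we have $h(q)=0$, so \eqref{eq:homotopy} reads $\Theta(q)=h(\delta q)$. Summing over the vertices of $Q$ gives $1=\Theta(1)=h(\delta1)=0$, a contradiction.
\end{proof}

Taking $\Omega=\Gamma/\Lambda$ proves Theorem \ref{introthm:overlap}.

\subsection{Overlap to waists}

Since Theorem \ref{thm:overlap} allows infinite $\Omega$, a single cocompact lattice controls every finite volume quotient of $X$.

\begin{proof}[Proof of Theorem \ref{introthm:waist}]
Passing to a finite cover multiplies the volume of $M$ and the Hausdorff measure of each fiber by the same number. So we may assume that $M=\Lambda\backslash X$ for a torsion free lattice $\Lambda<G$.

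By \cite{Borel}, the group $G$ has a torsion free cocompact lattice $\Gamma$. We fix one, independently of $M$. Let $\Gamma$ act on $\Omega=\Lambda\backslash G$ by $\gamma\cdot\Lambda g=\Lambda g\gamma^{-1}$. As $G$ is simple, this action is ergodic by Moore's theorem \cite[Theorem 2.2.6]{Zimmer}. By Theorem \ref{thm:cowling} it is $k$-tempered, with $k$ depending only on $G$.

The map $(\Lambda g,x)\mapsto f(\Lambda gx)$ is $\Gamma$-invariant. Theorem \ref{thm:overlap} gives a fiber $Z$ of $f$ with
\begin{equation}\label{eq:hit}
\sum_{\sigma\in\Sigma_m}\mu\{\Lambda g~:~\Lambda g\sigma\cap Z\neq\emptyset\}\geq\beta.
\end{equation}

Consider a ball $B(z,s)\subseteq M$ with $0<s\leq1$. Each smooth simplex $\sigma\in\Sigma_m$ is covered by at most $Cs^{-m}$ balls $B(x_i,s)$. If $\Lambda g\sigma$ meets $B(z,s)$, then some $\Lambda gx_i$ lies in $B(z,2s)$. For fixed $i$, the point $\Lambda gx_i$ is uniformly distributed in $M$. The volume of $B(z,2s)$ is at most that of a ball of the same radius in $X$, which is at most $Cs^N$. Hence
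\[\sum_{\sigma\in\Sigma_m}\mu\{\Lambda g~:~\Lambda g\sigma\cap B(z,s)\neq\emptyset\}\leq\frac{C's^{N-m}}{\vol(M)},\]
with $C'$ independent of $M$.

By \eqref{eq:hit}, every countable cover of $Z$ by balls of radii $s_i\leq1$ therefore satisfies
\[\sum_is_i^{N-m}\geq\frac{\beta}{C'}\vol(M).\]
This is the required lower bound on the Hausdorff measure of $Z$.
\end{proof}

\end{document}
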